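# Beating Christofides without maximum entropy: a deterministic $(3/2-10^{-6})$-approximation for metric TSP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that rounds any solution $x$ of the subtour relaxation of the metric traveling salesman problem to a tour of cost at most $(3/2-10^{-6})\,c(x)$. The best published improvement over $3/2$ was about $10^{-34}$. Our proof uses neither maximum-entropy trees nor the structure theory of near-minimum cuts. It combines a matroid-intersection construction of two coupled spanning trees, a nowhere-zero flow argument, and the deletion of tree edges before parity correction.

## 1. Introduction

Let $c$ be a metric on a finite set $V$ with $|V|\ge3$. The subtour relaxation minimizes $c(x)=\sum_e c_ex_e$ subject to

$$x\ge0,\qquad x(\delta(v))=2\quad(v\in V),\qquad x(\delta(X))\ge2\quad(\emptyset\ne X\subsetneq V).$$

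**Previous results.** Christofides [3] and Serdyukov [19] gave a $3/2$-approximation, and Wolsey [22] showed that their tour costs at most $\frac32c(x)$. The integrality gap is conjectured to be $4/3$.

Karlin, Klein and Oveis Gharan [12, 13, 14] lowered the approximation ratio and the bound on the gap to $3/2-10^{-36}$ by analyzing maximum-entropy spanning trees. Gurvits, Klein and Leake [7] obtained about $3/2-10^{-34}$. A preprint of Song [20] sharpens the improvement further, to my knowledge to the order of $10^{-30}$; I have not been able to verify that figure.

Much larger improvements were known only in special cases. For half-integral $x$, the bound $1.49993$ of [11] was improved to $1.49842$ by Gupta, Lee, Li, Mucha, Newman and Sarkar [5], and to $1.49776$ by Klein and Taziki [15]. For graphic metrics the best ratio is $89/64$ [6]. The authors of [5] asked whether combinatorial techniques such as matroid intersection can give progress on the general problem. We show that they can.

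**Theorem 1.** *There is a deterministic polynomial-time algorithm that, given a metric $c$ and any feasible solution $x$ of the subtour relaxation, finds a Hamiltonian cycle of cost at most $(3/2-10^{-6})\,c(x)$.*

So $3/2-10^{-6}$ bounds both the approximation ratio and the integrality gap. By the parsimonious property [4], the same bounds hold for the minimum-cost 2-edge-connected spanning multisubgraph problem. By [21], every larger ratio is achievable for path TSP. The theorem does not improve the special-case bounds above, and the $4/3$ conjecture remains open.

**Outline.** We return the cheapest of four tours. The first is the Christofides–Serdyukov tour. It suffices unless a minimum spanning tree costs nearly $c(x)$. In that case the clusters formed by Kruskal's algorithm have, on average, cut value nearly 2. We then ask whether clusters mostly merge along bundles of edges of total $x$-value nearly 1.

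* If they do, we find two spanning trees that both use most of these bundles. A suitable even subgraph of their union leads to a tour of cost close to $\frac{22}{15}c(x)$ (Section 3).
* If they do not, we delete tree edges and correct parity with the unmodified vector $x/2$. The correction repairs each deletion with probability greater than $1/2$, which saves cost. This gives two more tours (Sections 4–6).

Several ideas come from earlier work. Matroid intersection was used for TSP rounding in [1, 8, 5]. Our pairs of edges are inspired by the removable pairings of Mömke and Svensson [16] and by the tours of Jin, Klein and Williamson [10]. The flow argument adapts Jaeger's proof of the 8-flow theorem [9]. Deleting edges before parity correction is an idea of Sebő and van Zuylen [18] for path TSP.

## 2. Preliminaries

A *tour* is a connected spanning multigraph with even degrees. It can be shortcut to a Hamiltonian cycle at no extra cost. We write $E(X)$ for the edges inside $X$, $x(X,Y)$ for the $x$-value of the edges between $X$ and $Y$, and $a^+=\max(a,0)$.

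We use the following classical facts, all with polynomial-time algorithms (see [17]).

1. The spanning tree polytope on a vertex set $W$ is given by $y\ge0$, $y(E(W))=|W|-1$, and $y(E(X))\le|X|-1$ for nonempty $X$.
2. A point in the base polytopes of two matroids is a convex combination of polynomially many common bases.
3. A matroid in which every set $R$ satisfies $|R|\le4\operatorname{rank}(R)$ can be partitioned into four independent sets.
4. Let $x$ be feasible for the subtour relaxation, $c'\ge0$ any cost vector, and $O$ a vertex set of even size. A cheapest $O$-join (an edge set whose odd-degree vertices are exactly $O$) has cost at most $c'(x)/2$.

### 2.1 The root

Fix a vertex $o$ and add two copies $o',o''$ at distance zero from it. Replace each edge $ov$ by $o'v$ and $o''v$, each with half its $x$-value, and set $x_{oo'}=x_{oo''}=1$. This preserves feasibility and the cost $L=c(x)$, which we may assume positive.

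Let $W$ consist of all vertices except $o$. It suffices to find a tour that visits $W$. All spanning trees below are trees on $W$, while cuts $\delta(X)$ include the edges to $o$. For nonempty $X\subseteq W$ define the *excess*

$$\operatorname{ex}(X)=\tfrac12x(\delta(X))-1=|X|-1-x(E(X))\ge0 .$$

Since $\operatorname{ex}(W)=0$, the restriction of $x$ to $E(W)$ is in the spanning tree polytope. Any random spanning tree $T$ with marginals $x$ satisfies

$$\mathbb E[\operatorname{comp}(T[X])-1]=\operatorname{ex}(X),\tag{1}$$

where $\operatorname{comp}$ counts connected components.

Let $L-\Delta$ be the cost of a minimum spanning tree. By Fact 4, our **first tour** costs at most

$$\tfrac32L-\Delta.\tag{2}$$

### 2.2 Cost scales

For $\theta\ge0$, let $\mathcal P(\theta)$ be the partition of $W$ into the components of the graph of all edges of cost at most $\theta$. Put

$$\sigma(\theta)=x(\{e:c_e>\theta\})-(|\mathcal P(\theta)|-1)=\sum_{X\in\mathcal P(\theta)}\Big(\operatorname{ex}(X)+x(\{e\in E(X):c_e>\theta\})\Big).$$

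The first expression shows that $\int_0^\infty\sigma(\theta)\,d\theta=\Delta$. Set

$$\tau=\tfrac1{200},\qquad \theta_i=\theta_0(1+\tau)^i\quad(i\in\mathbb Z),\qquad Z=\sum_i\theta_i\,\sigma(\theta_i).$$

If $\log_{1+\tau}\theta_0$ is uniform in $[0,1]$, then $\mathbb EZ=\Delta/\ln(1+\tau)\le201\Delta$. Fix $\theta_0$ with

$$Z\le201\Delta.\tag{3}$$

To find one, try each positive edge cost as $\theta_0$. This suffices because lowering $\theta_0$ does not increase $Z$ until some $\theta_i$ passes an edge cost.

A *node* is a set $S\in\mathcal P(\theta_{i+1})\setminus\mathcal P(\theta_i)$ for some $i$. Its *scale* is $\theta_S=\theta_i$. Its *children* are the $k_S\ge2$ parts of $\mathcal P(\theta_i)$ that it contains. We denote children by lower-case letters, although they are vertex sets.

Every edge between two children of $S$ costs more than $\theta_S$. Call it *short* if it costs at most $(1+\tau)\theta_S$, and *long* otherwise. Let $\Gamma_S$ be the simple graph on the children in which $uv$ is a *link* if a short edge joins $u$ and $v$. This graph is connected.

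Choose a spanning tree of each $\Gamma_S$, a short edge for each chosen link, and a zero-cost spanning tree of each part of $\mathcal P(0)$. The result is a spanning tree of $W$, which we call *layered*. Kruskal's tree is layered, so

$$\sum_S\theta_S(k_S-1)\le L.\tag{4}$$

Each node has two error terms:

$$s_S=\operatorname{ex}(S)+x(\text{long edges between children of }S),\qquad w_S=\sum_{v\text{ child of }S}\operatorname{ex}(v).$$

Over the nodes of scale $\theta_i$, these sum to at most $\sigma(\theta_{i+1})$ and $\sigma(\theta_i)$ respectively. Hence

$$\sum_S\theta_Ss_S\le \frac Z{1+\tau},\qquad \sum_S\theta_Sw_S\le Z.\tag{5}$$

We omit the subscript $S$ when the node is clear.

### 2.3 The defect of a node

Identifying two vertices of a graph raises its cyclomatic number by at most one. This gives the following.

**Observation 2.** *For a spanning tree $T$ and a node $S$, view the edges of $T$ between distinct children as a multigraph on the children. Its cyclomatic number is at most $\sum_v(\operatorname{comp}(T[v])-1)$. If $T$ has marginals $x$, this bound has expectation $w_S$.*

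Fix a distribution of spanning trees $T$ with marginals $x$ and polynomial support. For each node $S$, let $I_S(T)$ be a maximal set of short edges of $T$ forming a forest on the children of $S$. For a link $uv$, let $z_{uv}$ be the probability that $I_S(T)$ contains an edge between $u$ and $v$.

For a set $Q$ of children, $z(Q)$ denotes the total on the links inside $Q$, and $z(v,Q)$ the total on the links from $v$ to $Q$. The short edges of $S$ have total $x$-value $k-1-s+w$. So, by Observation 2,

$$z_{uv}\le x(u,v),\qquad z(Q)\le|Q|-1\quad(Q\neq\emptyset),\qquad z(\Gamma_S)\ge k-1-s.\tag{6}$$

Put $h_{uv}=(2z_{uv}-1)^+\le z_{uv}$. The *defect* of $S$ is

$$\mu_S=k_S-1-h(\Gamma_S).$$

It is small when $z$ is close to the incidence vector of a spanning tree of $\Gamma_S$.

## 3. A tour from two trees

Fix a laminar family on $W$, and a linear order of $W$ in which every member of the family is an interval.

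**Lemma 3.** *There is a random pair $(T_1,T_2)$ of spanning trees, each with marginals $x$, with the following property. Direct the edges of $T_1$ forward in the order and those of $T_2$ backward. Then at least two arcs leave every nonempty set $K\subseteq W\setminus\{o',o''\}$.*

*Proof.* Take a forward and a backward copy of each edge $e\in E(W)$, and give each copy the value $x_e$. The first matroid is the direct sum of the graphic matroids on the forward copies and on the backward copies. The second is the partition matroid whose bases have out-degree 1 at $o'$ and $o''$, and out-degree 2 elsewhere.

Each edge at a vertex $v$ has exactly one copy leaving $v$. So our vector lies in both base polytopes, and Fact 2 gives the distribution. The vertices of $K$ are the tails of $2|K|$ arcs, of which at most $2(|K|-1)$ lie inside $K$. ∎

Fix an outcome $(T_1,T_2)$, and treat the two trees as disjoint edge sets. A *pair* for two siblings $u,v$ of the laminar family consists of edges $e\in T_1$ and $f\in T_2$ that both join $u$ to $v$, where $T_1[u]$ and $T_1[v]$ are required to be connected.

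**Lemma 4.** *Let $\Pi$ be a set of pairs, with at most one for any two siblings. One can find a tour of cost at most*

$$\frac{22}{15}c(T_1)+\frac8{15}c(T_2)-\frac8{15}\sum_{(e,f)\in\Pi}\min(c_e,c_f).$$

*Proof.* Let $H$ consist of $T_1$, $T_2$ and an extra zero-cost edge $o'o''$. Let $\mathcal C$ be its cycle space over $\mathbb F_2$, that is, the space of subgraphs with even degrees. Write $\chi_e$ for the coordinate functional of an edge $e$. For $e\in T_1$ define a functional on $\mathcal C$ by

$$\rho_e=\begin{cases}\chi_e+\chi_f&\text{if }(e,f)\in\Pi,\\ \chi_e&\text{if $e$ is unpaired.}\end{cases}$$

*Step 1: every $\rho_e$ is nonzero.* An unpaired $e$ lies on a cycle, because $T_2$ is spanning.

Suppose $\chi_e+\chi_f$ vanishes on $\mathcal C$ for a pair joining $u$ and $v$. Then $\{e,f\}$ is a cut $\delta_H(K)$. This cut does not separate $o'$ from $o''$, so we may choose $K$ to contain neither. Since $T_1[u]$ and $T_1[v]$ are connected, one of $u,v$ lies inside $K$ and the other lies outside. As $u$ and $v$ are intervals, the arcs $e$ and $f$ run between them in opposite directions. So exactly one arc leaves $K$, contradicting Lemma 3.

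*Step 2: a set $R$ of distinct functionals $\rho_e$ of rank $r$ has at most $4r$ elements.* The edges outside $T_1$ give coordinates on $\mathcal C$. Hence there is a set $B$ of $r$ such edges for which restriction to the cycle space of $T_1+B$ is injective on the span of $R$.

At most $r$ members of $R$ come from pairs with $f\in B$. The others restrict to distinct nonzero functionals $\chi_e$, with $e$ ranging over some $A\subseteq T_1$. Thus no cut of $T_1+B$ consists of one or two edges of $A$.

Contract all edges outside $A$. The resulting connected graph has cyclomatic number at most $r$. If it has one vertex, then $|A|\le r$. Otherwise it has minimum degree at least 3, hence at most $2|A|/3$ vertices, and so $|A|\le3r$. In both cases $|R|\le4r$.

*Step 3: a biased even subgraph.* By Fact 3, the distinct functionals split into four linearly independent sets. Choose $C_j\in\mathcal C$ on which every functional of the $j$th set equals 1. Let

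$$C=\sum_{j=1}^4\omega_jC_j,\qquad \omega\text{ uniform in }\mathbb F_2^4\setminus\{0\}.$$

Every $\rho_e(C)$ equals 1 with probability $8/15$. Every edge lies in $C$ with probability $0$ or $8/15$.

*Step 4: the tour.* Add to $C$ two copies of each $e\in T_1$ for which neither $e$ nor its partner, if it has one, lies in $C$. All degrees remain even.

The ends of every $e\in T_1$ are now connected. The only case to check is a pair $(e,f)$ for siblings $u,v$ with $f\in C$. There the ends of $e$ are joined through $T_1[u]$, $f$ and $T_1[v]$, and we use induction on $|u\cup v|$. So we have a tour.

An unpaired $e\in T_1$ contributes $(\frac8{15}+2\cdot\frac7{15})c_e=\frac{22}{15}c_e$ in expectation. An unpaired $f\in T_2$ contributes at most $\frac8{15}c_f$. For a pair, $\chi_e(C)$ and $\chi_f(C)$ are distinct linear functions of $\omega$, so there are three cases:

| Case | only $e$ in $C$ | only $f$ in $C$ | both | neither | expected cost |
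|---|---|---|---|---|---|
| $\chi_f(C)\equiv0$ | 8/15 | 0 | 0 | 7/15 | $22c_e/15$ |
| $\chi_e(C)\equiv0$ | 0 | 8/15 | 0 | 7/15 | $(14c_e+8c_f)/15$ |
| otherwise | 4/15 | 4/15 | 4/15 | 3/15 | $(14c_e+8c_f)/15$ |

Each cost is at most $(22c_e+8c_f-8\min(c_e,c_f))/15$. Take the best of the 15 tours. ∎

*Example.* Suppose $W$ can be split recursively in two, down to singletons, through sets of excess zero. By (1), every two siblings have a pair. The cheaper edges of these pairs form a spanning tree, so Lemma 4 gives a tour of cost at most $\frac{22}{15}L+\frac8{15}\Delta$. Together with (2), this gives the ratio $34/23$ for such $x$, with no half-integrality assumption.

In general we use the laminar family of nodes and their children.

**Proposition 5 (second tour).** *One can find a tour of cost at most*

$$\frac{22}{15}L+\frac8{15}\Big(\Delta+(1+\tau)\sum_S\theta_S(\mu_S+6w_S)\Big).$$

*Proof.* Fix a node $S$. Call a link *heavy* if $z_{uv}>1/2$. If a child $v$ has more than four heavy links, their total $h$-value is at most $2x(\delta(v))-4=4\operatorname{ex}(v)$. Discard all links at such children, and let $\mathcal B$ be the set of remaining heavy links.

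By Observation 2, for $j=1,2$, the expected number of links $uv\in\mathcal B$ for which $T_j$ has an edge between $u$ and $v$ is at least $z(\mathcal B)-w$. So the expected number for which both trees do is at least

$$2z(\mathcal B)-|\mathcal B|-2w=h(\mathcal B)-2w.$$

Next discard the links at children $v$ with $T_1[v]$ disconnected. By (1), this loses at most $4\operatorname{ex}(v)$ in expectation at each child with at most four heavy links. The remaining links give a set $\Pi_S$ of pairs with $\mathbb E|\Pi_S|\ge h(\Gamma_S)-6w$.

These links form a forest, since a cycle among them would give a cycle in $T_1$. Take the cheaper edge of each pair, and add $k-1-|\Pi_S|$ short edges to connect the children. Over all nodes, and with zero-cost edges added, this gives a spanning tree of $W$. Hence

$$\sum_{(e,f)\in\Pi}\min(c_e,c_f)\ge L-\Delta-(1+\tau)\sum_S\theta_S(k_S-1-|\Pi_S|).$$

Apply Lemma 4 and take expectations. The distribution has polynomial support, so we can try every outcome. ∎

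## 4. Tools for deleting edges

### 4.1 Deletion before parity correction

**Lemma 6.** *Let $T$ be a spanning tree and $D\subseteq T$. Suppose each $t\in D$ has sets $U_t\subseteq K_t\subseteq W$ such that:*

1. *$T[K_t]$ is connected and contains $t$;*
2. *$K_{t'}\subsetneq K_t$ for every other $t'\in D$ in $T[K_t]$;*
3. *$|\delta(U_t)\cap(T\setminus D)|$ is odd.*

*Let $R_t$ be the set of all edges joining the two components of $T[K_t]-t$. One can find a tour of cost at most*

$$c(T)+\frac L2-\sum_{t\in D}c_t\big(1-x(\delta(U_t)\setminus R_t)\big).$$

We call the term of $t$ in this sum its *saving*.

*Proof.* Let $O$ be the set of odd-degree vertices of $T\setminus D$. Let $J$ be a cheapest $O$-join for the costs

$$c'_e=c_e+\sum_{t:\ e\in\delta(U_t)\setminus R_t}2c_t.$$

To $(T\setminus D)+J$, add two copies of every $t$ with $J\cap R_t=\emptyset$. All degrees are even. By induction on $|K_t|$, the ends of every $t\in D$ are connected, so this is a tour.

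By condition 3, $J$ meets every $\delta(U_t)$. Whenever $t$ is doubled, $J$ therefore contains an edge of $\delta(U_t)\setminus R_t$. So the tour costs at most $c(T\setminus D)+c'(J)$, and Fact 4 gives $c'(J)\le c'(x)/2$. ∎

### 4.2 An inequality for blocks

Fix a node $S$. Let $Q$ be a set of children inducing a connected subgraph of $\Gamma_S$, and identify $Q$ with this subgraph. Define

$$\ell_Q(v)=x(\delta(v))-z(v,Q)\ge0\quad(v\in Q),\qquad \operatorname{def}(Q)=|Q|-1-z(Q)\ge0.$$

We call $\ell_Q(v)$ the *lost mass* at $v$, and write $\ell_Q(M)$ for its sum over a set $M$.

The *blocks* of $Q$ are its maximal 2-connected subgraphs and its bridges. Let $B$ be a block, and let $M\subseteq B$ be nonempty and contain no cut vertex of $Q$. All links of $Q$ at $M$ lie in $B$. So for both $y=z$ and $y=h$,

$$\sum_{v\in M}y(v,Q)\le y(B)+y(M)\le y(B)+|M|-1.$$

These two choices give, respectively,

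$$\ell_Q(M)\ge2-|B\setminus M|,\tag{7}$$

$$|B|-1-h(B)\le|B\setminus M|-2+\sum_{v\in M}(2-h(v,Q)).\tag{8}$$

**Lemma 7.** *Suppose $m$ vertices of $Q$ are marked. Let $M$ be the set of unmarked vertices that are not cut vertices of $Q$. Then*

$$|Q|-1-h(Q)\le\tfrac32(m-2)^++2\operatorname{def}(Q)+\sum_{v\in M}\Big(2-h(v,Q)+\tfrac12\ell_Q(v)\Big).$$

*Proof.* The case $|Q|=1$ is trivial. Otherwise put $j_B=|B\setminus M|-2$ for each block $B$. We claim that

$$|B|-1-h(B)\le j_B+\tfrac12j_B^++2\operatorname{def}(B)+\sum_{v\in B\cap M}(2-h(v,Q)).$$

If $B$ meets $M$, this follows from (8). If $B$ misses $M$ and is a single link or a triangle, then $h\ge2z-1$ bounds the left side by $j_B+2\operatorname{def}(B)$. If $B$ misses $M$ and $|B|\ge4$, the left side is at most $j_B+1\le j_B+\frac12j_B^+$.

By (7), $j_B^+\le j_B+\ell_Q(B\cap M)$. A connected graph with $b$ blocks has at most $2b-2$ incidences between blocks and cut vertices, so $\sum_Bj_B\le m-2$. Now sum the claim over all blocks, using $\sum_B(|B|-1)=|Q|-1$. ∎

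## 5. Deletion at the boundary of a node

For a child $v$ of $S$, let $a_v=x(\delta(v)\cap\delta(S))$. Call two children with the largest values of $a_v$ the *ends* of $S$. In this section $\ell$ denotes lost mass with respect to all of $\Gamma_S$. Put

$$\Lambda_S=\sum_{v\text{ not an end}}\ell(v).$$

We show that a large $\Lambda_S$ yields a saving.

**Proposition 8 (third tour).** *There are numbers $\varphi_S\ge0$ with*

$$\Lambda_S\le8\varphi_S+10s_S+5w_S,\tag{9}$$

*such that one can find a tour of cost at most $\frac32L-\frac1{50}\sum_S\theta_S\varphi_S$.*

*Proof.* **Choice of $\varphi$.** We have $\ell(v)\ge a_v$ and $\sum_va_v=2+2\operatorname{ex}(S)$. By (6),

$$\sum_v\ell(v)\le2+2s+2w.\tag{10}$$

Call a child *eligible* if it is neither an end nor a cut vertex of $\Gamma_S$. Let $\alpha$ be the largest $a_v$ of an eligible child, or $0$ if there is none. Both ends have $a_v\ge\alpha$, so

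$$\Lambda_S\le2-2\alpha+2s+2w.\tag{11}$$

If $\alpha>3/4$, then three children have $a_v>3/4$, so $s>1/8$. Then (11) gives $\Lambda_S\le6s+2w$, and we set $\varphi=0$.

Otherwise let $A=0.9-\alpha/2$. We will choose a set $\mathcal U_S$ of eligible children and put

$$b=\sum_{u\in\mathcal U_S}a_u,\qquad \pi=b(A-b/2),\qquad \varphi=(\pi-s-0.075w)^+.$$

*Case 1: the eligible children have total $a$-value at least $A$.* Adding them one at a time, choose $\mathcal U_S$ with $|b-A|\le\alpha/2$. Then

$$\pi\ge A^2/2-\alpha^2/8=0.405-0.45\alpha.$$

Since $\alpha\le3/4$, this gives $8\pi\ge2-2\alpha$. By (11), $\Lambda_S\le8\pi+2s+2w$.

*Case 2: their total is less than $A$.* Let $\mathcal U_S$ contain all of them. Then $\pi\ge bA/2\ge b/4$. By (10), $\sum_v(\ell(v)-a_v)\le2s+2w$, so the eligible children have lost mass at most $b+2s+2w$.

If $\Gamma_S$ has cut vertices, it has two blocks containing exactly one cut vertex each. By (7) and (10), the cut vertices then have total lost mass at most $2s+2w$. Thus $\Lambda_S\le4\pi+4s+4w$.

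In both cases (9) follows from $\pi\le\varphi+s+0.075w$.

**Choice of a tree.** From now on consider only nodes with $\varphi_S>0$. For a spanning tree $T$ and $u\in\mathcal U_S$, let $n_u=|T\cap\delta(u)\cap\delta(S)|$, and let $m_u$ be the number of edges of $T$ between $u$ and $S\setminus u$. Put $N=\sum_un_u$ and

$$f_S(T)=N-\binom N2-\sum_u\binom{n_u}2-\big(|S|-1-|T\cap E(S)|\big)-\frac1{20}\sum_un_um_u .$$

Call $S$ *active* if $T[S]$ is connected and some $u\in\mathcal U_S$ has $n_u=1$. In that case fix one such child $u(S)$. The first four terms of $f_S$ sum to at most 1, and to at most 0 if $S$ is inactive. So $f_S(T)\le1-m_{u(S)}/20$ for active $S$, and $f_S(T)\le0$ otherwise.

View $f_S$ as a multilinear polynomial in the edge indicators. It has degree at most two, and its quadratic coefficients are nonpositive. Since $a_u<1$, no root edge $oo'$ or $oo''$ contributes to $a_u$. Evaluating at $x$ therefore gives

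$$f_S(x)\ge b-\frac{b^2}2-\frac{\alpha b}2-\operatorname{ex}(S)-\frac1{20}\sum_ua_u(2+2\operatorname{ex}(u))\ge\varphi_S.$$

The function $F=-c+\frac1{50}\sum_S\theta_Sf_S$ is convex along every direction $\mathbf 1_e-\mathbf 1_f$. So pipage rounding, in the exchange form of [2], finds a tree $T$ with $F(T)\ge F(x)$.

Explicitly, take two distinct trees $T',T''$ in a convex decomposition of the current point. Choose $e\in T'\setminus T''$ and $f\in T''\setminus T'$ such that $T'-e+f$ and $T''-f+e$ are both trees. By convexity, one of these two replacements does not decrease $F$. Repeat until the two trees coincide, and continue until one tree remains.

This tree satisfies

$$c(T)-\frac1{50}\sum_{S\text{ active}}\theta_S\Big(1-\frac{m_{u(S)}}{20}\Big)\le L-\frac1{50}\sum_S\theta_S\varphi_S.\tag{12}$$

**The tour.** For an active node $S$ with $u=u(S)$, fix the following *operation*. Keep one edge $t_S$ of $T$ between $u$ and $S\setminus u$, and remove the other $m_u-1$. Then add $m_u-1$ edges of cost at most $(1+\tau)\theta_S$ that make both $u$ and $S\setminus u$ connected. This is possible because $u$ is not a cut vertex of $\Gamma_S$. The cost rises by at most $\tau\theta_Sm_u$.

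The operation replaces $T[S]$ by another spanning tree of $S$. It changes nothing inside a smaller active node $S'\subset S$, because $S'$ lies within a child of $S$ and $T[S']$ is connected. So any set of operations can be performed together. Perform each independently with probability $1/5$, obtaining a spanning tree $T^*$.

The unique edge of $T$ in $\delta(u)\cap\delta(S)$ joins two children of some node $S^+\supsetneq S$. Call $S$ *successful* if:

* its operation is performed;
* no operation is performed at $S^+$;
* the other operations add an even number of edges to $\delta(u)$.

A sum of $j$ independent Bernoulli$(1/5)$ variables is even with probability $\frac12(1+(3/5)^j)\ge\frac12$. So $S$ is successful with probability at least $\frac15\cdot\frac45\cdot\frac12=\frac2{25}$.

Apply Lemma 6 to $T^*$, deleting $t=t_S$ for each successful $S$, with $K_t=S$ and $U_t=u(S)$. The conditions for success give the required parity. The saving is at least $\theta_S(1-a_u)\ge\theta_S/4$. The expected cost of the tour is therefore at most

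$$c(T)+\frac L2+\sum_{S\text{ active}}\theta_S\Big(\frac{\tau m_{u(S)}}5-\frac1{50}\Big).$$

Since $\tau/5=1/1000$, inequality (12) gives the claimed bound. The success probabilities are easy to compute after fixing any of the coins, so the method of conditional expectations removes the randomness. ∎

## 6. Deletion inside a node

**Proposition 9 (fourth tour).** *There are numbers $\psi_S\ge0$ with*

$$\mu_S\le0.0314(k_S-1)+3012\psi_S+4.57\Lambda_S+2s_S+13.14w_S,\tag{13}$$

*such that one can find a tour of cost at most $\frac32L-(1-\tau)\sum_S\theta_S\psi_S+2\tau Z$.*

The proof occupies this section.

### 6.1 A splitting process

Fix a node $S$. We maintain disjoint connected sets of children, called *parts*, and a set of marked children. Initially all children form one part, and only the two ends are marked. We write $\ell(v)$ for the lost mass of $v$ with respect to its current part.

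Let $v$ be an unmarked vertex of a part $Q$ that is not a cut vertex of $Q$ and has at least two neighbors in $Q$. Call a neighbor $p$ *extreme* if all other neighbors of $v$ in $Q$ lie in one component of $Q-v-p$. There are at least two extreme neighbors: take the leaves of a minimal subtree of $Q-v$ containing all neighbors of $v$.

A *move* is a triple $(v,p,q)$, where $v$ is as above, $p$ is an extreme neighbor, and $q\ne p$ is a neighbor in $Q$ with $z_{vq}\ge z_{vp}$. Put $\eta=1-z_{vp}$. The *value* of the move is

$$\gamma=(1-3\tau)\eta-\ell(v).$$

To perform the move, let $Y$ be the component of $Q-v-p$ containing $q$, and let $X=Q\setminus(Y\cup\{v\})$. Replace $Q$ by the parts $X$ and $Y$, discard $v$, and mark $p$. Three properties follow from the definitions:

* $X$ is connected and contains $p$.
* The only neighbor of $v$ in $X$ is $p$.
* There is a link between $X$ and $Y$, and every such link is incident to $p$.

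Set $g_0=0.0052$. Repeatedly perform a move of maximum value, as long as this value is at least $g_0$. Define

$$\psi_S=\sum_{\text{moves performed}}(\gamma-g_0).$$

At any stage, let $\Lambda$ be the total lost mass of the unmarked vertices in the parts, and let $d=\sum_Q\operatorname{def}(Q)$. Initially $\Lambda=\Lambda_S$, and $d\le s$ by (6).

For a move, put $\beta=\eta-\ell(v)$ and $\kappa=z_{vp}+z(p,Y)$. Then

$$z(v,Y)=x(\delta(v))-\ell(v)-z_{vp}=1+\beta+2\operatorname{ex}(v).$$

The move increases $\Lambda$ by at most

$$z(v,Y)+z(p,Y)-\ell(v)=2\beta+2\operatorname{ex}(v)+\kappa,$$

and changes $d$ by

$$z(v,Y)+\kappa-2=\beta-1+2\operatorname{ex}(v)+\kappa.$$

The links counted by $\kappa$ never lie in a part again. So the values $\kappa$ belonging to one vertex $p$ sum to at most $x(\delta(p))=2+2\operatorname{ex}(p)$. Each child serves as $v$ at most once, and no child serves as both $v$ and $p$. Over the first $G$ moves we thus have $\sum(2\operatorname{ex}(v)+\kappa)\le2G+2w$. After these moves,

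$$\Lambda\le\Lambda_S+2\sum\beta+2G+2w,\qquad d\le s+\sum\beta+G+2w.\tag{14}$$

We will also use $\gamma\le\beta\le\gamma+3\tau$.

### 6.2 Proof of (13)

For $g\ge g_0$, consider the first stage at which no move has value at least $g$. Let $G=G(g)$ be the number of moves made so far. All of them have value at least $g$, so

$$\int_{g_0}^\infty G(g)\,dg\le\psi_S.\tag{15}$$

At this stage, every unmarked vertex $v$ that is not a cut vertex of its part $Q$ satisfies

$$2-h(v,Q)\le4.07(\ell(v)+g).$$

Indeed, if $v$ has at most one neighbor in $Q$, then $\ell(v)\ge1$ and the inequality is trivial. Otherwise, take two extreme neighbors $p,q$ with $z_{vp}\le z_{vq}$. Then $2-h(v,Q)\le4\eta$. Since the move $(v,p,q)$ has value less than $g$, we have $\eta<(\ell(v)+g)/0.985$.

At most $G+2$ children are marked, and $\sum_Q(|Q|-1)=k-1-2G$. Summing Lemma 7 over the parts gives

$$\mu_S\le2G+\tfrac32G+2d+4.07g(k-1)+4.57\Lambda.$$

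Insert (14), and use $\sum\beta\le\psi_S+0.0202G$. The coefficient of $G$ becomes $14.64+11.14\cdot0.0202<15$. Hence

$$\mu_S\le4.07g(k-1)+15G(g)+12\psi_S+4.57\Lambda_S+2s+13.14w.$$

Average this over $g\in[g_0,g_0+0.005]$. The mean of $4.07g$ is below $0.0314$. By (15), the mean of $G(g)$ is at most $200\psi_S$. This proves (13).

### 6.3 The tour

Run the process to completion in every node. Then draw $T$ from the distribution of Section 2.3. We construct a layered tree $T^*$ and a set $D\subseteq T^*$. Whenever we choose a link of $\Gamma_S$, we represent it by an edge of $I_S(T)$ if possible. Otherwise we use any short edge representing it, and call that edge *new*.

Process the nodes from larger to smaller, and the moves of each node in the order performed. For a move $(v,p,q)$ in a part $Q$, put an edge $t$ representing $vq$ into both $T^*$ and $D$. Set $U_t=v$, and let $K_t$ be the union of the children in $Q$. Then count the edges of $T^*\setminus D$ already chosen in $\delta(v)$.

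* If the count is even, add the link $vp$ to $T^*$.
* If the count is odd, add a link from $p$ to $Y$ to $T^*$.

After all moves of the node, extend the links of $I_S(T)$ inside each final part to a spanning tree of that part, and add this tree to $T^*$.

By reverse induction on the moves, the chosen links form a spanning tree of every part that ever occurred. So $T^*$ is layered, and conditions 1 and 2 of Lemma 6 hold. No edge chosen after the move at $v$ lies in $\delta(v)$, so condition 3 holds too.

**Savings.** In the even case, $R_t$ contains all edges from $v$ to $Y$. Hence $x(\delta(v)\setminus R_t)\le\ell(v)+z_{vp}$, and the saving is at least $\theta_S(\eta-\ell(v))$. In the odd case, $R_t$ contains all edges from $v$ to $Q-v$, and the saving is at least $\theta_S(1-\ell(v))$. Here $\ell(v)$ is taken at the time of the move.

**Cost of $T^*$.** Let $\nu_S$ be the number of new edges at $S$, and let $I^*=T^*\cap\bigcup_SI_S(T)$. Put

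$$\sigma_T(\theta)=|\{e\in T:c_e>\theta\}|-(|\mathcal P(\theta)|-1),$$

so that $\mathbb E\sigma_T=\sigma$. Since $|\mathcal P(\theta_i)|-1=\sum_{S:\theta_S\ge\theta_i}(k_S-1)$, the number of edges of $T\setminus I^*$ of cost greater than $\theta_i$ is

$$\sigma_T(\theta_i)+\sum_{S:\,\theta_S\ge\theta_i}\nu_S.$$

Multiplying by $\theta_i-\theta_{i-1}$ and summing over $i$ gives

$$c(T\setminus I^*)\ge\frac\tau{1+\tau}\sum_i\theta_i\sigma_T(\theta_i)+\sum_S\theta_S\nu_S.$$

On the other hand, $c(T^*\setminus I^*)\le(1+\tau)\sum_S\theta_S\nu_S$. Using (5), we obtain

$$\mathbb E\,c(T^*)\le L+\tau\sum_S\theta_S(\mathbb E\nu_S-s_S).\tag{16}$$

**Balance.** We work in units of $\theta_S$, so (16) charges $\tau$ for each new edge. The final parts contain $d$ new edges in expectation, with $d$ taken at the end of the process.

For a move, let $j$ count the links among $vp,vq$ that $I_S(T)$ does not represent. Then $\mathbb Ej\le2\eta$. The move uses $j$ new edges in the even case, and at most $j+1$ in the odd case. Since $1-\tau\ge(1-\tau)\eta$, its saving minus its charge is in both cases at least

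$$(1-\tau)\eta-\ell(v)-\tau j.$$

This has expectation at least $\gamma$. By Lemma 6, the tour has expected cost at most

$$\frac32L-\sum_S\theta_S\Big(\sum_{\text{moves}}\gamma-\tau(d-s_S)\Big).$$

By (14), the expression in parentheses is at least

$$\sum_{\text{moves}}\big((1-\tau)\gamma-\tau-3\tau^2\big)-2\tau w_S\ge(1-\tau)\psi_S-2\tau w_S,$$

because $(1-\tau)g_0\ge\tau+3\tau^2$. Now apply (5), and try every tree $T$ in the support. This proves Proposition 9. ∎

## 7. Proof of Theorem 1

Return the cheapest of the four tours. Each was constructed deterministically in polynomial time.

Normalize $L=1$, put $\varepsilon=10^{-6}$, and suppose that the first, third and fourth tours all cost more than $3/2-\varepsilon$. By (2), (3) and (5),

$$\Delta<\varepsilon,\qquad Z<201\varepsilon,\qquad\sum_S\theta_Ss_S<201\varepsilon,\qquad\sum_S\theta_Sw_S<201\varepsilon.$$

Propositions 8 and 9 give

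$$\sum_S\theta_S\varphi_S<50\varepsilon,\qquad\sum_S\theta_S\psi_S<\frac{\varepsilon+2\tau Z}{1-\tau}<3.1\varepsilon.$$

Substituting (9) into (13) yields

$$\mu_S+6w_S\le0.0314(k_S-1)+3012\psi_S+37\varphi_S+48s_S+42w_S.$$

With (4), it follows that

$$\sum_S\theta_S(\mu_S+6w_S)\le0.0314+(3012\cdot3.1+37\cdot50+90\cdot201)\,\varepsilon<0.061.$$

By Proposition 5, the second tour then costs at most

$$\frac{22}{15}+\frac8{15}\big(10^{-6}+1.005\cdot0.061\big)<1.4994<\frac32-\varepsilon.$$

So one of the four tours costs at most $(3/2-10^{-6})L$. Shortcutting it completes the proof. ∎
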